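# Diffeomorphism-invariant black noise in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Black noises were known to exist over $\mathbb R$ and $\mathbb R^2$. We construct one over $\mathbb R^d$ for every $d$, and over every smooth manifold. It is invariant under all diffeomorphisms whose derivative has an arbitrary prescribed modulus of continuity. This is sharp: a noise invariant under all $C^1$ diffeomorphisms is classical.

## 1. Introduction

### Definitions

Let $\mathcal B$ be the algebra of subsets of $\mathbb R^d$ generated by the half-spaces $\{x_i<t\}$. All σ-fields are taken modulo null sets. A **noise over $\mathbb R^d$** is a probability space $(\Omega,\mathcal F,P)$ with separable $L^2$, together with σ-fields $(\mathcal F_A)_{A\in\mathcal B}$, such that:

- for disjoint $A,B$, the fields $\mathcal F_A,\mathcal F_B$ are independent and generate $\mathcal F_{A\cup B}$;
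- the $\mathcal F_A$ with $A$ bounded generate $\mathcal F$;
- there is a measurable, measure-preserving action of $\mathbb R^d$ in which $t$ carries $\mathcal F_A$ to $\mathcal F_{A+t}$.

Write $Q_A=E[\,\cdot\mid\mathcal F_A]$. Independence gives $Q_AQ_B=Q_{A\cap B}$. A variable $X\in L^2$ is **linear** if $Q_{A\cup B}X=Q_AX+Q_BX$ for disjoint $A,B$. The noise is **classical** if the linear variables generate $\mathcal F$, as they do for Gaussian and Poisson noise. It is **black** if $\mathcal F$ is nontrivial and $0$ is the only linear variable.

For open $O$, let $\mathcal F(O)$ be generated by the $\mathcal F_A$ with $A$ bounded and $\bar A\subset O$. The noise is **invariant** under a homeomorphism $g$ if some automorphism of the measure algebra carries $\mathcal F(O)$ onto $\mathcal F(gO)$ for every open $O$.

### Previous results

Tsirelson and Vershik [TV] proved that a black noise exists over $\mathbb R$. Further examples come from stochastic flows [T1], the directed landscape [HP] and the critical stochastic heat flow [GT]. The last lives in $2+1$ dimensions, but [GT] factorizes it in time only.

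Three examples have been established over $\mathbb R^2$:

- critical percolation, by Schramm and Smirnov [SS];
- the Brownian web, by Ellis and Feldheim [EF];
- the directed landscape, by Ganguly, Ginsburg and Himwich [GGH] in 2026.

The percolation noise is conformally invariant. See [T2, §1.6] for a survey of the earlier examples. To our knowledge, the existence of a black noise over $\mathbb R^d$ was open for every $d\ge3$, and no diffeomorphism-invariant example was known over $\mathbb R^2$.

### New results

A *modulus* is a nonzero, continuous, concave function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$. A $C^1$ diffeomorphism $g$ between open sets is $C^{1,\omega}$ if on each compact set it satisfies a bound $\|Dg(x)-Dg(y)\|\le C\omega(|x-y|)$. This class is closed under composition and inversion, and contains all $C^2$ diffeomorphisms. A set is **thin** if it is a countable union of sets of Hausdorff dimension less than $d$.

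**Theorem A.** *Let $d\ge1$ and let $\omega$ be a modulus. There are a nontrivial Polish probability space $(\Omega,\mathcal F,P)$ and σ-fields $\mathcal F(O)$, for open $O\subset\mathbb R^d$, with $\mathcal F(\mathbb R^d)=\mathcal F$ and the following properties.*

*(a) Disjoint open sets have independent σ-fields.*

*(b) If $O_i\subset O$ are open and $O\setminus\bigcup_iO_i$ is thin, then $\mathcal F(O)=\bigvee_i\mathcal F(O_i)$.*

*(c) Every $C^{1,\omega}$ diffeomorphism $g:O\to O'$ induces a measure-preserving isomorphism $g^*:\mathcal F(O')\to\mathcal F(O)$. We have $(hg)^*=g^*h^*$, and for open $U\subset O$ the restriction of $g^*$ to $\mathcal F(gU)$ is $(g|_U)^*$. The affine group acts through a continuous action on $\Omega$. The $C^2$ diffeomorphisms of $\mathbb R^d$, with the $C^2_{\rm loc}$ topology, act strongly continuously on $L^2$.*

*(d) The fields $\mathcal F_A=\mathcal F(\operatorname{int}A)$ form a black noise over $\mathbb R^d$.*

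By (a) and (b), the factorization extends to the algebra of all sets with thin boundary.

**Theorem B.**

*(i) A noise over $\mathbb R^d$ that is invariant under every compactly supported $C^1$ diffeomorphism is classical.*

*(ii) For every black noise over $\mathbb R^d$ there is a compact Lebesgue-null set $Z$ with $\mathcal F(\mathbb R^d\setminus Z)\neq\mathcal F$.*

Thus in Theorem A one cannot replace $C^{1,\omega}$ by $C^1$, nor "thin" by "null".

**Corollary C.**

*(i) Every smooth second-countable manifold of positive dimension carries a black noise, indexed by the sets with thin boundary and invariant under all $C^{1,\omega}$ diffeomorphisms. In particular, every sphere $S^d$ carries a Möbius-invariant black noise.*

*(ii) Over each $\mathbb R^d$ there are uncountably many non-isomorphic black noises invariant under all smooth diffeomorphisms.*

In (i), diffeomorphism invariance replaces the translation axiom. In (ii), an isomorphism need only match the fields $\mathcal F_A$ for every $A$.

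### Method

We use the central idea of Liebscher's work on product systems [L, §§3–4], which extends Tsirelson's theory of spectral sets [T1]. A family of commuting projections that is multiplicative over regions encodes a random closed set. The measure class of this set is an invariant, and the finite sets account exactly for the classical part.

A diffeomorphism-invariant black noise therefore requires a random perfect set whose law is quasi-invariant under diffeomorphisms. We prove Theorem B(i) by showing that this is impossible for the $C^1$ group.

Theorem A runs the idea backwards. We start from a random binary Cantor set whose branch points carry frames, so that a diffeomorphism hardly disturbs its fine generations. Other quasi-invariant random sets with accumulation points appear in [N, GMS]. Liebscher's converse construction turns a measure class into a product of Hilbert spaces, whereas a noise needs exact independence. We obtain this by superposing infinitely many such Cantor sets, each branch point being a rare close pair in two almost-Poisson processes. The use of a projective limit over scales goes back to [TV].

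The proofs use only standard probability and functional analysis.

## 2. The construction

### Frames and scales

Let $\Gamma=\mathbb R^d\rtimes GL_d(\mathbb R)$, with product $(x,A)(y,B)=(x+Ay,AB)$ and projection $\pi(x,A)=x$. Its left Haar measure is
$$m=|\det A|^{-d-1}\,dx\,dA,$$
and $m(E^{-1})=\int_E|\det A|\,dm$. A $C^1$ diffeomorphism $g:O\to O'$ lifts to a homeomorphism
$$\hat g:\pi^{-1}O\to\pi^{-1}O',\qquad \hat g(x,A)=(g(x),Dg(x)A).$$
By change of variables, $\hat g$ preserves $m$. For affine $g$ it is a left translation of $\Gamma$.

Put $\varepsilon_n=2^{-n-2}/d$ and $\lambda_0=r_{-1}=\rho_{-1}=1$. Given $\lambda_n$ and a number $r_n>0$, define
$$K_n=\{(y,B):|y|\le r_n,\ \|B-I\|\le\varepsilon_n\},\qquad \kappa_n=m(K_n),$$
$$\theta_n=\sqrt{\lambda_n\kappa_n},\qquad \lambda_{n+1}=\frac{\lambda_n}{\theta_n},\qquad \rho_n=\frac{r_n}{4^n\lambda_{n+1}}.$$
Since $\theta_n\to0$ as $r_n\to0$, we can choose $r_0,r_1,\dots$ successively so that
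$$r_n\le\min\{r_{n-1}/4,\ 2^{-n^2}\},\qquad 4^n\lambda_n\Big(\theta_n+r_n+\frac{\omega(r_n)}{\varepsilon_n}\Big)\le\rho_{n-1}.\tag{1}$$
Then $\theta_n\le1$, the $\lambda_n$ increase, and the $\rho_n\le1$ decrease. Moreover,
$$\lambda_{n+1}\kappa_n=\theta_n,\qquad \lambda_{n+1}^2\kappa_n=\lambda_n,\qquad m(K_n^{-1})\le2\kappa_n.\tag{2}$$

The level-$k$ *descendants* of a point $p\in\Gamma$ at level $n\le k$ are the points $pb_n\cdots b_{k-1}$ with $b_j\in K_j$. All products $b_n\cdots b_{k-1}$ lie in the compact set
$$\Delta=\{(y,B):|y|\le1,\ \|B^{\pm1}\|\le2\}.$$

For $p=(x,A)$, let $B_n(p)\subset\mathbb R^d$ be the closed ball with centre $x$ and radius $2r_n\|A\|$. By (1),
$$B_{n+1}(pb)\subset B_n(p)\qquad(b\in K_n).\tag{3}$$
For open $O\subset\mathbb R^d$, the open sets $O^{(n)}=\{p:B_n(p)\subset O\}$ increase to $\pi^{-1}O$. If $L\subset O^{(n)}$ is compact, all descendants of its points, starting from any level $\ge n$, lie in the compact set
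$$L^+=L\Delta\cap\pi^{-1}\Big(\bigcup_{p\in L}B_n(p)\Big)\subset\pi^{-1}O.$$

Constants $C$ may depend on $d$ and on fixed compact sets and maps, but not on the running level.

### A tree of point processes

For locally finite counting measures $\xi,\zeta$ on $\Gamma$, define
$$(\xi\star_n\zeta)(dp)=\zeta(pK_n)\,\xi(dp).$$
An atom $p$ of $\xi$ is thus kept once for each partner it has among the atoms of $\zeta$ in $pK_n$.

Let $\Omega$ be the space of families $\Pi=(\Pi_w)$ of locally finite counting measures on $\Gamma$, indexed by finite binary words. It is Polish in the product of the vague topologies.

Define a law $P^N$ as follows. For $|w|=N$, the $\Pi_w$ are independent Poisson processes of intensity $\lambda_Nm$. For $|w|>N$ they vanish. For $|w|<N$,
$$\Pi_w=\Pi_{w0}\star_{|w|}\Pi_{w1}.\tag{4}$$
By induction and (2), the processes of each level $n\le N$ are independent and have mean measure $\lambda_nm$.

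We write $d_{TV}(\mu,\nu)=\sup_E|\mu(E)-\nu(E)|$.

**Lemma 1.** *Let $\xi,\zeta$ be independent Poisson processes of intensity $\lambda_{n+1}m$. On a compact set $L$, the law of $\xi\star_n\zeta$ is within total variation distance $5\lambda_n\theta_nm(L)$ of the Poisson law of intensity $\lambda_nm$.*

*Proof.* Condition on the atoms $p_1,p_2,\dots$ of $\xi$ in $L$. Put
$$V_i=p_iK_n\cap\bigcup_{j\ne i}p_jK_n,\qquad a_i=\lambda_{n+1}m(V_i).$$
Let $N_i$ be $\zeta(p_iK_n\setminus V_i)$ plus a fresh Poisson variable of mean $a_i$. The $N_i$ are conditionally independent Poisson variables of mean $\theta_n$. The probability that $N_i\ne\zeta(p_iK_n)$ for some $i$ is at most
$$2E\sum_ia_i\le2\lambda_{n+1}^3\,m(L)\,\kappa_n\,m(K_n^{-1})\le4\lambda_n\theta_nm(L).$$

Now couple each $N_i$, independently, to a Bernoulli variable of mean $\theta_n$, with error probability at most $\theta_n^2$. The total cost is at most $\lambda_{n+1}m(L)\theta_n^2=\lambda_n\theta_nm(L)$. The Bernoulli thinning of $\xi$ is Poisson of intensity $\lambda_nm$. ∎

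Call an event *local* if it depends on the restrictions of finitely many $\Pi_w$ to a compact set.

**Lemma 2.** *There is a probability $P$ on $\Omega$ with $P^N(E)\to P(E)$ for every local event $E$. Under $P$:*

1. *Equation (4) holds almost surely for all $w$.*
2. *The processes of level $n$ are independent, with mean measures at most $\lambda_nm$.*
3. *On a compact set $L$, their joint law is within total variation distance $C_L2^{-n}\rho_{n-1}$ of that of independent Poisson processes of intensity $\lambda_nm$.*

*Proof.* The family $(\Pi_w|_L)_{|w|\le N}$ is a function of $(\Pi_w|_{L\Delta})_{|w|=N}$. By Lemma 1 and (1), its laws under $P^N$ and $P^{N+1}$ differ by at most
$$5\cdot2^N\lambda_N\theta_N\,m(L\Delta)\le C_L2^{-N}\rho_{N-1}.$$
This is summable, so the local marginals converge in total variation. The limits are consistent, and Kolmogorov's extension theorem gives $P$. Summing over $N\ge n$ gives statement 3.

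The recursion and the independence can be checked on local events. The bound on the means follows by truncation and monotone convergence. ∎

The measure $P$ is nontrivial. Indeed, take $U_n$ inside a fixed compact set with $\lambda_nm(U_n)=1$. Then $P(\Pi_w(U_n)=0)\to e^{-1}$ as $|w|=n\to\infty$.

Finally, define
$$\mathcal F(O)=\sigma\big(\Pi_w|_{O^{(|w|)}}:\ w\text{ a word}\big).$$
These fields increase with $O$, and $\mathcal F(\mathbb R^d)=\mathcal F$.

## 3. Independence and generation

*Proof of Theorem A(a).* Under $P^N$, by (3), the restrictions $\Pi_w|_{O^{(|w|)}}$ are functions of the level-$N$ Poisson processes on $\pi^{-1}O$. The families belonging to disjoint open sets are therefore independent under $P^N$. This passes to $P$ for local events, and then to the σ-fields they generate. ∎

*Proof of Theorem A(b).* Fix a word $w$ of length $n$ and a compact set $L\subset O^{(n)}$. We must show that $\Pi_w|_L$ is measurable with respect to $\bigvee_i\mathcal F(O_i)$.

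For $k\ge n$, a *$k$-tree* is a family $(p_v)_{|v|\le k-n}$ with
$$p_\varnothing\in L,\qquad p_{v0}=p_v,\qquad p_{v1}=p_vb_v,\quad b_v\in K_{n+|v|}.$$
It is *occupied* if each leaf $p_u$ is an atom of $\Pi_{wu}$. In that case every $p_v$ is an atom of $\Pi_{wv}$. Iterating (4) gives the finite sum
$$\Pi_w|_L=\sum_{\text{occupied }k\text{-trees}}\Big(\prod_{|u|=k-n}\Pi_{wu}\{p_u\}\Big)\delta_{p_\varnothing}.\tag{5}$$

Let $\Sigma_k$ be the union of the balls $B_k(p_u)$ over all leaves of occupied $k$-trees. By (3), these are decreasing compact subsets of $O$. Put $\Sigma=\bigcap_k\Sigma_k$.

We claim that $\Sigma$ almost surely misses any given thin set. By left invariance, the change of variables from the leaves to $(p_\varnothing,(b_v))$ preserves the product of copies of $m$. By (2),
$$\lambda_k^{2^{k-n}}\prod_{|v|<k-n}\kappa_{n+|v|}=\lambda_n.$$
By Lemma 2, the mean measure of the occupied $k$-trees is therefore at most
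$$\lambda_n\,m|_L(dp_\varnothing)\prod_v\frac{m|_{K_{n+|v|}}(db_v)}{\kappa_{n+|v|}}.$$

Fix a leaf $u$, the $b_v$, and the matrix part of $p_\varnothing$. Then $\pi(p_u)$ is a fixed translate of $\pi(p_\varnothing)$, and $B_k(p_u)$ has radius at most $Cr_k$. Integrating first over $\pi(p_\varnothing)$ shows that, for any ball $V$ of radius $t$,
$$P(\Sigma\cap V\ne\emptyset)\le P(\Sigma_k\cap V\neq\emptyset)\le C2^k(t+r_k)^d.$$
For small $t$, take $k=\lceil\sqrt{\log_2(1/t)}\rceil$. Then $r_k\le t$, so the bound is at most $C_st^s$ for every $s<d$. A set of dimension less than $s$ has covers by small balls with $\sum t_i^s$ arbitrarily small. This proves the claim.

Almost surely, then, $\Sigma\subset\bigcup_iO_i$. By compactness, some $\Sigma_{k_0}$ is covered by the $O_i$. By the Lebesgue number lemma, for all large $k$ each ball making up $\Sigma_k$ lies in a single $O_i$.

For such $k$, the right side of (5) is unchanged when the level-$k$ processes are restricted to $\bigcup_iO_i^{(k)}$. These restrictions are $\bigvee_i\mathcal F(O_i)$-measurable, since the union has a countable subcover. Hence so is their almost sure limit in (5), namely $\Pi_w|_L$. ∎

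Left translations of $\Gamma$ commute with $\star_n$ and preserve every $P^N$, so they preserve $P$. In particular, spatial translations act continuously on $\Omega$ and shift the fields $\mathcal F(O)$. Sets in $\mathcal B$ have thin boundary. Thus $\mathcal F_A=\mathcal F(\operatorname{int}A)$ is a noise, and by (b) the two meanings of $\mathcal F(O)$ agree.

## 4. Blackness

*Proof of Theorem A(d).* Let $X$ be linear. The variables
$$f=\Phi\big((\Pi_w|_L)_{|w|=n}\big),\qquad |\Phi|\le1,\quad L\text{ compact},\quad n\ge0,$$
span a dense subspace of $L^2$. It suffices to show that $E[Xf]=0$ for each of them.

Put $L'=L\Delta\Delta$ and let $k\ge n$. Consider a family $\xi=(\xi_u)_{|u|=k+1}$ of finite counting measures on $L'$, with total mass $|\xi|$. A *bond* of $\xi$ consists of an atom $p$ of some $\xi_{w0}$ and an atom $q\in pK_k$ of $\xi_{w1}$. Applying (4) repeatedly and then $\Phi$ gives
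$$f=\Psi\big((\Pi_u|_{L'})_{|u|=k+1}\big),$$
where $|\Psi|\le1$ and $\Psi(\xi)$ depends only on the bonds of $\xi$, counted with multiplicity.

**Cutting into slabs.** Let $O_j=\{j\rho_k<x_1<(j+1)\rho_k\}$. We use at most $C/\rho_k$ consecutive slabs, whose closures cover $\pi L'$. Put
$$\xi^j=\big(\Pi_u|_{L'\cap O_j^{(k+1)}}\big)_{|u|=k+1},\qquad \tilde f=\Psi\Big(\sum_j\xi^j\Big).$$
The omitted part of $L'$ has measure at most $Cr_{k+1}/\rho_k$. By (1),
$$P(f\ne\tilde f)\le C2^k\lambda_{k+1}r_{k+1}/\rho_k\le C2^{-k}.\tag{6}$$

**The effect of one slab.** Each $\xi^j$ is $\mathcal F(O_j)$-measurable, and these fields are independent. Hence
$$E[\tilde f\mid\mathcal F(O_j)]=\varphi_j(\xi^j),\qquad\text{where }\ \varphi_j(\xi)=E\,\Psi\Big(\xi+\sum_{i\ne j}\xi^i\Big).$$

Suppose the deterministic family $\xi$ has no bond. Adding it can change $\Psi$ only if one of its atoms forms a bond with an atom of $\sum_{i\neq j}\xi^i$. For each atom of $\xi$, the expected number of such partners is at most
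$$\lambda_{k+1}\max\{m(K_k),m(K_k^{-1})\}\le2\theta_k.$$
So $|\varphi_j(\xi)-\varphi_j(0)|\le4\theta_k|\xi|$ in this case. In all cases the difference is at most $2$. Therefore
$$\operatorname{Var}\varphi_j(\xi^j)\le4P(\xi^j\text{ has a bond})+16\,E\min\{1,\theta_k^2|\xi^j|^2\}.\tag{7}$$

**Summing over slabs.** If a bond $p=(x,A)$, $q=p(y,B)$ lies over one slab, then $|(Ay)_1|\le\rho_k$. Uniformly for $p\in L'$, this confines $(y,B)$ to a fraction at most $C\rho_k/r_k$ of $K_k$. By Lemma 2, (2) and the definition of $\rho_k$,
$$\sum_jP(\xi^j\text{ has a bond})\le C2^k\lambda_{k+1}^2\kappa_k\frac{\rho_k}{r_k}\le C2^{-k}.$$

For the last term in (7), replace the level-$(k+1)$ processes by independent Poisson processes. By Lemma 2 this costs at most $C2^{-k}\rho_k$ per slab, hence $C2^{-k}$ in total. After the replacement, $|\xi^j|$ is Poisson with a mean $a_j$ satisfying
$$a_j\le C2^k\lambda_{k+1}\rho_k\le C,\qquad \sum_ja_j\le C2^k\lambda_{k+1}.$$
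Consequently
$$\theta_k^2\sum_j(a_j+a_j^2)\le C2^k\lambda_k\theta_k\le C2^{-k}.$$
Altogether,
$$\sum_j\operatorname{Var}E[\tilde f\mid\mathcal F(O_j)]\le C2^{-k}.\tag{8}$$

**Conclusion.** By linearity, $X$ is the orthogonal sum of the centred variables $E[X\mid\mathcal F(O_j)]$ and a centred remainder independent of $\tilde f$. Cauchy–Schwarz, (6) and (8) give
$$|E[Xf]|\le C2^{-k/2}\|X\|_2.$$
Let $k\to\infty$. ∎

## 5. The action of diffeomorphisms

Fix a $C^{1,\omega}$ diffeomorphism $g:O\to O'$. The measures $\hat g_*\Pi_w$ on $\pi^{-1}O'$ need not satisfy (4). We show that locally they violate it at only finitely many levels, and then repair those levels.

For compact $M\subset\pi^{-1}O'$ and large $k$, let $E_k(M)$ be the event that, for some $w$ of length $k$,
$$\hat g_*\Pi_w\ne(\hat g_*\Pi_{w0})\star_k(\hat g_*\Pi_{w1})\quad\text{on }M.$$

**Lemma 3.** *There are $C$ and $k_0$ such that, for $k\ge k_0$, the event $E_k(M)$ has probability at most $C2^{-k}$ under $P$ and under every $P^N$ with $N>k$.*

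*Proof.* Let $p=(x,A)\in\hat g^{-1}M$ and $b=(y,B)\in K_k$. Put $H=Dg(x)A$. Then
$$\hat g(p)^{-1}\hat g(pb)=\Big(H^{-1}\big(g(x+Ay)-g(x)\big),\ H^{-1}Dg(x+Ay)AB\Big).$$
By concavity, $\omega(Ct)\le C\omega(t)$ for $C\ge1$. So, uniformly in $p$ and $b$, this equals
$$\big(y+O(r_k\omega(r_k)),\ B+O(\omega(r_k))\big).$$

Hence $\hat g(pK_k)\subset\hat g(p)K_k'$, where $K'_k$ is $K_k$ with both radii multiplied by $1+\delta$, and $\delta=C\omega(r_k)/\varepsilon_k\to0$. The Lebesgue volume of $K_k'$ is $(1+\delta)^{d+d^2}$ times that of $K_k$. The density of $m$ is bounded above and below near the identity, so $m(K'_k)-\kappa_k\le C\delta\kappa_k$.

Both $\hat g(pK_k)$ and $\hat g(p)K_k$ have measure $\kappa_k$ and lie in $\hat g(p)K_k'$. Therefore the symmetric difference
$$W_p=pK_k\ \triangle\ \hat g^{-1}\big(\hat g(p)K_k\big)$$
has measure at most $C\delta\kappa_k$.

On $E_k(M)$, some $\Pi_{w0}$ has an atom $p\in\hat g^{-1}M$ with $\Pi_{w1}(W_p)>0$. By independence, (2) and (1), the probability of this is at most
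$$C2^k\lambda_{k+1}^2\kappa_k\,\omega(r_k)/\varepsilon_k\le C2^{-k}.\qquad∎$$

*Proof of Theorem A(c).* A *consistent family on $O'$* consists of locally finite counting measures $\xi_w$ on $O'^{(|w|)}$ satisfying (4) there. Write $\Pi|O'$ for the consistent family obtained by restricting $\Pi$.

Write $\xi\approx\zeta$ if, on each compact subset of $\pi^{-1}O'$, the measures $\xi_w$ and $\zeta_w$ are defined and equal for all sufficiently long $w$. In a consistent family, $\xi_w|_L$ is determined by the restriction of any deeper level to $L^+$. Thus **two consistent families related by $\approx$ are equal**.

*Definition of the action.* For $|w|\le k$, compute a measure $\Pi^{g,k}_w$ on $O'^{(|w|)}$ by applying (4) repeatedly to $(\hat g_*\Pi_u)_{|u|=k}$. On a compact $L\subset O'^{(|w|)}$, we have $\Pi_w^{g,k+1}=\Pi_w^{g,k}$ outside $E_k(L^+)$. By Lemma 3 and Borel–Cantelli, the sequence almost surely stabilizes on each such $L$. Its limit $\Pi^g$ is a consistent family on $O'$.

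Moreover, $\Pi^g\approx\hat g_*\Pi$. Indeed, any compact $M\subset\pi^{-1}O'$ lies in some $O'^{(n)}$. The two families agree on $M$ at all levels beyond both $n$ and the last occurrence of $E_k(M^+)$.

The compact set $\hat g^{-1}L^+$ lies in $O^{(k)}$ for large $k$. Hence $\Pi^g=G_g(\Pi|O)$ for an almost everywhere defined measurable map $G_g$.

*The law is preserved.* Let $Y$ be a finite list of restrictions $\Pi_w|_{L_w}$, with $L_w\subset O'^{(|w|)}$ compact. Let $Y^k$ be the corresponding list for $\Pi^{g,k}$.

Under $P^N$, the lists $Y^N$ and $Y$ have the same law, because $\hat g$ preserves $m$. Lemma 3 gives $P^N(Y^k\ne Y^N)\le C2^{-k}$ for $N>k\geq k_0$. So the laws of $Y^k$ and $Y$ under $P^N$ differ by at most $C2^{-k}$. Both lists are local, so the same holds under $P$. Letting $k\to\infty$ shows that $\Pi^g$ has the law of $\Pi|O'$. Therefore
$$g^*\big(\Phi(\Pi|O')\big)=\Phi(\Pi^g)$$
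defines a measure-preserving embedding of $\mathcal F(O')$ in $\mathcal F(O)$.

*Composition and restriction.* Let $h:O'\to O''$ be another $C^{1,\omega}$ diffeomorphism. By the equality of laws, $G_h(\Pi^g)$ is almost surely defined, and
$$G_h(\Pi^g)\approx\hat h_*\Pi^g\approx\hat h_*\hat g_*\Pi\approx\Pi^{hg}.$$
Both ends are consistent, so they are equal. This gives $(hg)^*=g^*h^*$. Since $\mathrm{id}^*=\mathrm{id}$, each $g^*$ is onto.

The same uniqueness gives $\Pi^{g|_U}=\Pi^g|gU$. For affine $g$ it gives $\Pi^g=\hat g_*\Pi$, which is a continuous action on $\Omega$.

*Continuity.* Let $g_i\to\mathrm{id}$ in $C^2_{\rm loc}$ be diffeomorphisms of $\mathbb R^d$. The constants in Lemma 3 can be taken independent of $i$.

Almost surely, no atoms $p,q$ of two different processes of the same level satisfy $p^{-1}q\in\bigcup_j\partial K_j$. For fixed $k$, it follows that $\Pi_w^{g_i,k}\to\Pi_w$ vaguely, almost surely. By Lemma 3, $\Pi^{g_i}\to\Pi$ in probability. Hence $g_i^*f\to f$ in $L^2$ for bounded continuous $f$, and by density for all $f\in L^2$. ∎

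This completes the proof of Theorem A.

*Proof of Corollary C(i).* Cover the manifold $\mathcal M$ by countably many coordinate balls $U_i$ with smooth boundaries. Put
$$V_i=U_i\setminus\bigcup_{j<i}\bar U_j,\qquad V=\bigcup_iV_i.$$
The complement of $V$ lies in $\bigcup_i\partial U_i$, so it is thin. Choosing charts with disjoint images gives a diffeomorphism $\iota$ of $V$ onto an open subset of $\mathbb R^d$. Set
$$\mathcal F^{\mathcal M}(U)=\mathcal F(\iota(U\cap V)).$$
Properties (a) and (b) are inherited.

A diffeomorphism $g$ acts by $(\iota g\iota^{-1})^*$, where $\iota g\iota^{-1}$ is taken on $\iota(V\cap g^{-1}V)$. By (b), its domain and range both have σ-field $\mathcal F(\iota V)$. Covariance and the group law follow from (c), after removing further thin sets.

If $X$ is linear for this noise, then $E[X\mid\mathcal F(\iota V_i)]$ is linear for the noise over $\mathbb R^d$, and so vanishes. By additivity, $E[X\mid\mathcal F^{\mathcal M}(V_1\cup\dots\cup V_i)]=0$ for all $i$. Martingale convergence gives $X=0$. ∎

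## 6. Random sets and rigidity

In this section the noise over $\mathbb R^d$ is arbitrary. Lemmas 4 and 5 are $d$-dimensional forms of results of Liebscher [L, §3] and Tsirelson [T1]. We include their proofs. Dyadic cubes are half-open and have side at most $1$.

**Lemma 4.** *There is a unique projection-valued measure $J$ on the space of compact sets $S\subset\mathbb R^d$, including $\emptyset$, such that*
$$J\{S\subset O\}=E[\,\cdot\mid\mathcal F(O)]\qquad(O\text{ open}).\tag{9}$$
*Each fixed hyperplane $\{x_i=t\}$ is missed by $J$-almost every $S$. For each dyadic cube $D$, we have $J\{S\cap D=\emptyset\}=Q_{D^c}$.*

*Proof.* The commuting projections $1-Q_{D^c}$ have a joint spectral measure on the $\{0,1\}$-valued functions of dyadic cubes. Call $D$ *marked* if its value is $1$. Since $Q_{D^c}$ is the product of the corresponding projections for the children of $D$, a cube is marked exactly when one of its children is.

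Let $S$ be the intersection, over all generations, of the union of the closures of the marked cubes. It is closed, and it meets the closure of every marked cube.

For a finite union $B$ of dyadic cubes, let $G_B$ be the event that no cube disjoint from $B$ is marked. Its projection is
$$\bigwedge_{D\cap B=\emptyset}Q_{D^c}=Q_B.$$
Indeed, each $Q_{D^c}$ here dominates $Q_B$. Conversely, if $B'\supset B$ is another finite union and $f\in L^2(\mathcal F_{B'})$, then $Q_{(B'\setminus B)^c}f=Q_Bf$. Such $f$ are dense.

We have $\{S\subset\operatorname{int}B\}\subset G_B\subset\{S\subset\bar B\}$. Taking the directed union over $\bar B\subset O$ shows that the event "$S$ is a compact subset of $O$" has projection $E[\,\cdot\mid\mathcal F(O)]$. With $O=\mathbb R^d$, this shows that $S$ is compact almost everywhere, and (9) follows. The events in (9) form a generating π-system, which gives uniqueness.

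The monotone families $t\mapsto Q_{\{x_i<t\}}$ and $t\mapsto Q_{\{x_i\ge t\}}$ have at most countably many strong discontinuities, by separability. By translation invariance they have none. Hence $\mathcal F(\{x_i\ne t\})=\mathcal F$, so $S$ misses $\{x_i=t\}$ almost everywhere.

In particular $S$ misses all dyadic boundaries. So, almost everywhere, $D$ is marked exactly when $S\cap D\neq\emptyset$. ∎

Fix a probability measure $\mu$ with the same null sets as $J$. It exists because $L^2$ is separable.

**Lemma 5.** *If $S$ is finite $\mu$-almost surely, the noise is classical. If the noise is black, then $S$ almost surely has no isolated points, and it is nonempty with positive probability.*

*Proof.* By (9), $J\{S=\emptyset\}$ projects onto the constants. Let $X$ lie in the range of $J\{|S|=1\}$. For $A\in\mathcal B$,
$$X=J\{S\subset\operatorname{int}A\}X+J\{S\subset\operatorname{int}A^c\}X.$$
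The first term is $\mathcal F_A$-measurable. The second is centred and $\mathcal F_{A^c}$-measurable. So $Q_AX=J\{S\subset A\}X$, which is additive in $A$. Thus $X$ is linear.

For a dyadic cube $D$, write $L^2=L^2(\mathcal F_D)\otimes L^2(\mathcal F_{D^c})$. The event $\{|S\cap D|=1\}$ is determined by the marks of the subcubes of $D$. Its projection therefore has the form $e_D\otimes1$. Since $Q_D=J\{S\subset D\}$, the range $H_D$ of $e_D$ is the range of $J\{|S|=1,\ S\subset D\}$. It consists of linear variables.

For disjoint dyadic cubes $D_1,\dots,D_l$, the projection of the event
$$\{S\subset D_1\cup\dots\cup D_l,\ \ |S\cap D_i|=1\text{ for all }i\}$$
has range $H_{D_1}\otimes\dots\otimes H_{D_l}$. These countably many events cover the nonempty finite sets. So if $S$ is almost surely finite, products of linear variables span a dense subspace of $L^2$.

If the noise is black, every $e_D$ vanishes, which excludes isolated points. Nontriviality of $\mathcal F$ gives $\mu(S\ne\emptyset)>0$. ∎

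The next statement is the obstruction to $C^1$ symmetry. Let $G$ be the group of increasing $C^1$ diffeomorphisms of $[0,1]$.

**Proposition 6.** *Let $\nu$ be a $G$-quasi-invariant law of a compact set $Y\subset[0,1]$, with $\nu(t\in Y)=0$ for every $t$. Then $Y$ is almost surely finite.*

*Proof.* Suppose not. Conditioning on an invariant event, we may assume that $Y$ is almost surely infinite.

*Step 1: maps near the identity barely change $\nu$.* In the $C^1$ topology, $G$ is a Baire space. The measures $g_*\nu$ lie in the separable space $L^1(\nu)$. Choose a dense sequence $(\nu_j)$ among them. The sets
$$\{g:d_{TV}(g_*\nu,\nu_j)\le1/8\}$$
cover $G$. They are closed, since total variation is a supremum over continuous test functions. So one of them has an interior point $g_0$. For all $g$ in some neighbourhood $\mathcal U$ of the identity,
$$d_{TV}(g_*\nu,\nu)=d_{TV}\big((g_0g)_*\nu,(g_0)_*\nu\big)\le1/4.\tag{10}$$

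Choose $\delta\in(0,1)$ so small that all the maps
$$g_k(t)=t+\frac{\delta\sin2\pi kt}{2\pi k},\qquad k\ge1,$$
lie in $\mathcal U$, and so that
$$c:=\int_0^1\cos(2\pi u+\delta\sin2\pi u)\,du=-\frac\delta2+O(\delta^2)$$
is nonzero. Fix an integer $N\ge40/c^2$.

*Step 2: selecting $N$ points with a joint density.* Divide $[0,1]$ into $M$ equal intervals. Almost surely $Y$ avoids their endpoints. Let $H$ be the event that it avoids them and meets at least $N$ of the intervals. Choose $M$ with $\nu(H)\ge0.9$.

On $H$, let $t_1(Y),\dots,t_N(Y)$ be the minima of $Y$ in the first $N$ intervals it meets. If $g\in G$ preserves each interval, then it preserves $H$, and $t_i(gY)=g(t_i(Y))$.

For $s\in\mathbb R^M$, let $\phi_s$ act on the $j$th interval as the time-$s_j$ flow of the vector field $\sin^2(\pi Mt)$. This field has double zeros at the endpoints, so $\phi_s\in G$.

Let $T\subset\mathbb R^N$ be a null Borel set. The field is positive inside each interval, so for every $Y\in H$ the set $\{s:(t_i(\phi_sY))_i\in T\}$ is null. By Fubini, for some $s$,
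$$\nu\big(Y\in H,\ (t_i(\phi_sY))_i\in T\big)=0.$$
Quasi-invariance gives the same with $s=0$. Thus, conditionally on $H$, the vector $(t_1,\dots,t_N)$ has a density.

*Step 3: a test that detects $g_k$.* Let $k\to\infty$ through multiples of $M$, so that $g_k$ preserves each interval. By the Riemann–Lebesgue lemma, conditionally on $H$, the numbers $kt_i \bmod 1$ converge jointly in law to independent uniform variables. Put
$$T_k(Y)=\frac1N\sum_{i=1}^N\cos2\pi kt_i(Y).$$
The limit law of $T_k(Y)$ has mean $0$, and that of $T_k(g_kY)$ has mean $c$. Both have variance at most $1/N$. For $A_k=H\cap\{|T_k|<|c|/2\}$, Chebyshev's inequality gives
$$\liminf_k\nu(A_k)\ge0.81,\qquad\limsup_k\,(g_k)_*\nu(A_k)\le0.1.$$
This contradicts (10). ∎

*Proof of Theorem B(i).* Suppose the noise is invariant under $g$, and let $U$ be the corresponding unitary operator. Uniqueness in Lemma 4 gives $UJ(E)U^{-1}=J(gE)$. Hence $\mu$ is quasi-invariant under $g$.

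Let $Y$ be the projection of $S\cap[0,1]^d$ to the first axis. By Lemma 4, it almost surely misses each fixed point.

Extend a given $\phi\in G$ to a compactly supported $C^1$ diffeomorphism of $\mathbb R$. Take a smooth compactly supported $\chi:\mathbb R^{d-1}\to[0,1]$ equal to $1$ on $[0,1]^{d-1}$. Then
$$g(x_1,x')=\big(x_1+\chi(x')(\phi(x_1)-x_1),\ x'\big)$$
is a compactly supported $C^1$ diffeomorphism, and $Y(gS)=\phi(Y(S))$. For $d=1$, take $g=\phi$.

By Proposition 6, $Y$ is almost surely finite. The same holds for every axis and every unit lattice cube. Since $S$ is compact, it is almost surely finite. Apply Lemma 5. ∎

*Proof of Theorem B(ii).* Condition $\mu$ on $S$ meeting a unit dyadic cube $D_0$ that it meets with positive probability. By Lemmas 4 and 5, every dyadic cube meeting $S$ contains infinitely many points of $S$.

We can therefore choose $0=n_0<n_1<\cdots$ so that the following holds with probability at least $1/2$. For every $j$, each generation-$n_j$ cube in $D_0$ that meets $S$ contains at least $j+2$ generation-$n_{j+1}$ cubes that meet $S$.

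For $j\ge1$, retain each generation-$n_j$ cube in $D_0$ with probability $1/2$, with all choices independent. Let $Z$ be the intersection over $j$ of the unions of the closures of the retained cubes. Then $Z$ is compact and almost surely null.

For $S$ as above, a nested sequence of retained cubes meeting $S$ exists with probability at least $\prod_{j\ge0}(1-2^{-j-2})>0$. In that case $S\cap Z\neq\emptyset$. By Fubini, some fixed null $Z$ satisfies $\mu(S\cap Z\ne\emptyset)>0$. By (9), $\mathcal F(\mathbb R^d\setminus Z)\ne\mathcal F$. ∎

*Proof of Corollary C(ii).* Take any sequence of black noises over $\mathbb R^d$. By Theorem B(i), the $i$th fails to be invariant under some compactly supported $C^1$ diffeomorphism $g_i$. Let $\omega_i$ be a bounded concave modulus of continuity for $Dg_i$, and put
$$\omega=\sum_i2^{-i}\,\frac{\omega_i}{\sup\omega_i}.$$
Theorem A gives a black noise invariant under all smooth diffeomorphisms and under every $g_i$. It is isomorphic to no member of the sequence. ∎
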